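\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\hf}{\frac{1}{2}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\lie}{\mathfrak{L}}
\newcommand{\sltwo}{\mathfrak{sl}_2}
\newcommand{\dl}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\met}[2]{\langle#1,#2\rangle}
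\newcommand{\metr}{\langle\cdot,\cdot\rangle}
\newcommand{\lb}[3]{\{{#1}\,{}_{#2}\,{#3}\}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Res}{\mathrm{Res}}
\newcommand{\To}{\longrightarrow}
\begin{document}

\title[Courant-Dorfman algebras and classical $W$-algebras]{Courant-Dorfman algebras and the classification of classical $W$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach a Courant-Dorfman algebra to every graded Poisson vertex
algebra and prove that, in the non-degenerate case, it is a complete
invariant. Over an arbitrary commutative ring containing a field of
characteristic zero, non-degenerate graded Poisson vertex algebras
without fields of weight $\hf$ are equivalent to non-degenerate
Courant-Dorfman algebras with a good grading; the inverse functor is
Drinfeld-Sokolov reduction. Over a field, we show that simple graded
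Poisson vertex algebras with finitely many generators are
automatically freely generated and non-degenerate. Consequently,
every simple Poisson vertex algebra of CFT type is, up to a factor of
symplectic bosons, the classical $W$-algebra of a unique quadratic
Lie algebra with an $\sltwo$-triple. This solves the completeness
problem for Drinfeld-Sokolov reductions. We also compute the
variational Poisson cohomology of these algebras.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Historical background}
The algebraic theory of Poisson brackets for fields in one space
dimension goes back to Gelfand and Dorfman \cite{GD}, and is nowadays
phrased in terms of Poisson vertex algebras \cite{BDSK}. Dorfman's
work on this subject \cite{Dorf}, together with Courant's work on
constrained mechanics \cite{Cou}, also produced the brackets which
bear their names. Roytenberg \cite{Roy} axiomatized these over an
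arbitrary commutative ring as \emph{Courant-Dorfman algebras}, and
constructed their standard complex. He pointed to evidence
\cite{AS,Bres} that they are the string-theoretic counterpart of
Poisson structures. Ekstrand and Zabzine \cite{EZ} made one part of
this precise: Courant-Dorfman algebras describe the Poisson vertex
algebras generated by fields of conformal weights $0$ and $1$.

Once fields of higher weight are allowed, the brackets become
non-linear, and one speaks of \emph{classical $W$-algebras}. The main
source of examples is the reduction of Drinfeld and Sokolov
\cite{DS}. In its general form it produces an algebra $\W(\g,f)$ from
a quadratic Lie algebra $\g$ and an $\sltwo$-triple $(e,x,f)$ in it.
In the other direction, Bowcock and Watts \cite{BW} extracted from a
$W$-algebra a finite-dimensional Lie algebra of ``vacuum-preserving
modes'', containing a copy of $\sltwo$. This raised the
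\emph{completeness problem}: is a $W$-algebra determined by that Lie
algebra, so that the Drinfeld-Sokolov list is complete? Evidence was
collected by Feh\'er, O'Raifeartaigh, Ruelle and Tsutsui \cite{FORT}.
Later De Sole, Kac and Wakimoto \cite{DKW} proposed a conjectural
classification of Poisson vertex algebras of CFT type, supported by
calculations with two generators. As far as we know, the problem has
remained open.

\subsection{The aim and content of this paper}
Our aim is to show that Courant-Dorfman algebras account for all
non-degenerate Poisson vertex algebras, whatever the weights of their
generators.

Let $\V=\bigoplus_{\Delta\geq0}\V_\Delta$ be a graded Poisson vertex
algebra, and let $\R=\V_0$. We construct a Courant-Dorfman algebra
$\E(\V)$ over $\R$, the \emph{vacuum algebra} of $\V$, with a grading
and a derivation $F$ of degree $-1$. We call $\V$
\emph{non-degenerate} if its generators form a finitely generated
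projective $\R$-module and the matrix of their two-point functions is
invertible. Our main result, Theorem \ref{thm:main}, says that for
$\V_{1/2}=0$ the assignment $\V\mapsto\E(\V)$ is an equivalence of
groupoids
$$
\left\{\begin{array}{c}\text{non-degenerate graded}\\
\text{Poisson vertex algebras over }\R\end{array}\right\}
\simeq
\left\{\begin{array}{c}\text{good Courant-Dorfman}\\
\text{algebras over }\R\end{array}\right\}.
$$
The inverse is a version of Drinfeld-Sokolov reduction. No smoothness
or finiteness is required of $\R$, and $\V$ need not contain a
Virasoro field. For $\R=C^\infty(M)$ the objects on the right are
Courant algebroids over $M$ with a grading and a nilpotent symmetry.

When $\R$ is the ground field and $\V$ is finitely generated,
non-degeneracy turns out to be equivalent to simplicity (Proposition
\ref{prop:simple}). This gives the solution of the completeness
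problem (Theorem \ref{thm:cft}): \emph{every simple Poisson vertex
algebra of CFT type is the tensor product of some $\W(\g,f)$ and an
algebra of symplectic bosons.} The Lie algebra $\g$ need not be
reductive. However, if the Virasoro field spans $\V_2$ and there are
no fields of weight $\hf$ or $1$, then $\g$ is simple (Corollary
\ref{cor:simple}). In particular, a second generator of weight
$\Delta>2$ can be adjoined to the Virasoro field to form a simple
algebra only for $\Delta=3,4,6$. Finally, the variational Poisson
cohomology of $\W(\g,f)$ is computed by the standard complex of its
vacuum algebra (Proposition \ref{prop:coh}).

The proof has two steps. The two-point functions make the linearized
fields into a lattice, and $\E(\V)$ is the discriminant module of this
lattice; positivity of the weights allows us to recover the lattice
from it. We then expand the bracket in powers of the fields. A Koszul
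complex shows that the linear terms are determined by the Dorfman
bracket on $\E(\V)$, and that the higher terms carry no further
invariants.

\subsection{On relation with other work}
When $\R$ is a field and $\V$ is conformal, the Lie algebra $\E(\V)$
is that of \cite{BW}. The Koszul argument of Lemma \ref{lem:koszul}
follows the method used by Getzler \cite{Get} and by De Sole and Kac
\cite{DK} to compute the cohomology of constant Hamiltonian
operators. The description of Drinfeld-Sokolov reduction by Dirac
brackets is well known for Lie algebras \cite{BFORW,DKV}, and good
gradings are taken from \cite{KRW,EK}. The splitting off of fields of
weight $\hf$ is the argument of Goddard and Schwimmer \cite{GS}.
Proposition \ref{prop:coh} was known for the affine and Virasoro
algebras \cite{BDK}. What we add is the vacuum algebra over a general
ring, the proof that it determines $\V$, and the passage from
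simplicity to non-degeneracy. We do not classify non-simple algebras,
and we do not address the conjecture of \cite{DKW} on scalar
Hamiltonian operators.

\subsection{Organization of the paper}
Section \ref{sec:def} contains the definitions. We construct the
vacuum algebra in Section \ref{sec:vac} and the reduction in Section
\ref{sec:red}, and prove in Section \ref{sec:main} that the two
constructions are mutually inverse. Section \ref{sec:appl} treats
simple algebras and cohomology, and Section \ref{sec:concl} lists some
remaining questions. Two routine constructions are placed in Appendix
\ref{app:jets}.

\section{Definitions and basic properties}\label{sec:def}

\subsection{Conventions and notation}
Throughout, $\KK$ is a field of characteristic zero and $\R$ is a
commutative $\KK$-algebra. Tensor, symmetric and exterior powers of
$\R$-modules are taken over $\R$. We write $M^\vee=\Hom_\R(M,\R)$;
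for graded modules the dual is taken degree by degree. A bilinear form
is \emph{perfect} if it identifies each of the two modules with the
dual of the other. Isomorphisms are required to be the identity on
$\R$ and to preserve gradings.

\subsection{Courant-Dorfman algebras and good gradings}
A \emph{Courant-Dorfman algebra} \cite{Roy} is an $\R$-module $\E$
with a symmetric $\R$-bilinear form $\metr$, a derivation
$\dl:\R\to\E$ and a $\KK$-bilinear bracket. Writing
$\rho(a)r=\met{a}{\dl r}$, the axioms are
\begin{enumerate}
\item $[a,rb]=r[a,b]+(\rho(a)r)b$;
\item $\rho(a)\met{b}{c}=\met{[a,b]}{c}+\met{b}{[a,c]}$;
\item $[a,b]+[b,a]=\dl\met{a}{b}$;
\item $[a,[b,c]]=[[a,b],c]+[b,[a,c]]$;
\item $[\dl r,a]=0$;
\item $\met{\dl r}{\dl s}=0$,
\end{enumerate}
for $a,b,c\in\E$ and $r,s\in\R$. For $\R=\KK$ this is a Lie algebra
with an invariant symmetric form; we call it \emph{quadratic} if it is
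finite-dimensional and the form is perfect.

\begin{defn}\label{def:good}
A \emph{good Courant-Dorfman algebra} is a Courant-Dorfman algebra
$\E$, finitely generated and projective over $\R$, with $\metr$
perfect, together with
\begin{itemize}
\item a grading $\E=\bigoplus_{j\in\hf\ZZ}\E_j$ by $\R$-submodules such that
$\dl\R\subset\E_0$, $[\E_i,\E_j]\subset\E_{i+j}$, and
$\met{\E_i}{\E_j}=0$ unless $i+j=0$;
\item an $\R$-linear map $F:\E\to\E$ of degree $-1$ which is
skew-symmetric, is a derivation of the bracket, and kills $\dl\R$.
\end{itemize}
We require $F:\E_j\to\E_{j-1}$ to be onto for $j\leq\hf$.
\end{defn}

\begin{lem}\label{lem:good}
In a good algebra, $\ker F$ is a direct summand concentrated in
degrees $\leq0$, and the form $\met{F\cdot}{\cdot}$ is perfect on any
graded complement to it.
\end{lem}
\begin{proof}
For $j\leq\hf$ the map $F|_{\E_j}$ is a split surjection. Taking
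transposes, it is a split injection for $j\geq\hf$. So the kernel and
the image of $F$ are direct summands, and the image is
$(\ker F)^\perp$.
\end{proof}

\subsection{Poisson vertex algebras}
A \emph{Poisson vertex algebra} is a commutative $\KK$-algebra $\V$
with a derivation $\dl$ and a $\KK$-bilinear bracket
$\lb{a}{\lambda}{b}=\sum_{n\geq0}\frac{\lambda^n}{n!}a_{(n)}b\in\V[\lambda]$
such that
\begin{gather*}
\lb{\dl a}{\lambda}{b}=-\lambda\lb{a}{\lambda}{b},\qquad
\lb{b}{\lambda}{a}=-\lb{a}{-\lambda-\dl}{b},\\
\lb{a}{\lambda}{bc}=\lb{a}{\lambda}{b}c+b\lb{a}{\lambda}{c},\\
\lb{a}{\lambda}{\lb{b}{\mu}{c}}-\lb{b}{\mu}{\lb{a}{\lambda}{c}}
=\lb{\lb{a}{\lambda}{b}}{\lambda+\mu}{c}.
\end{gather*}
The operators $a_{(n)}$ are derivations of the product, called
\emph{modes}. The axioms imply
$\lb{a}{\lambda}{\dl b}=(\lambda+\dl)\lb{a}{\lambda}{b}$ and
$$
\lb{ab}{\lambda}{c}=\lb{a}{\lambda+\dl}{c}_{\to}b+\lb{b}{\lambda+\dl}{c}_{\to}a,
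$$
where the arrow means that $\dl$ acts on the factor to its right.

We call $\V$ \emph{augmented over $\R$} if $\V=\R\oplus\V_+$, where
$\R$ is a subalgebra and $\V_+$ is an ideal of the commutative algebra
$\V$ containing $\dl\V$. The projection $\eps:\V\to\R$ is the
\emph{vacuum}. The module $N=\V_+/\V_+^2$ of linearized fields is an
$\R[\dl]$-module. By the Leibniz rules, the \emph{two-point function}
$$
B_\lambda(a,b)=\eps\lb{a}{\lambda}{b}\in\R[\lambda]
$$
is a well-defined $\R$-bilinear form on $N$. It satisfies
$$
B_\lambda(a,\dl b)=\lambda B_\lambda(a,b)=-B_\lambda(\dl a,b),\qquad
B_\lambda(b,a)=-B_{-\lambda}(a,b).
$$

We call $\V$ \emph{graded over $\R$} if it is a graded algebra
$\V=\bigoplus_{\Delta\in\hf\ZZ_{\geq0}}\V_\Delta$ with $\V_0=\R$, in
which $\dl$ and $\lambda$ have weight $1$ and the bracket has weight
$-1$. It is then augmented, with $\V_+=\bigoplus_{\Delta>0}\V_\Delta$.

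\begin{defn}\label{def:nondeg}
A graded $\V$ is \emph{non-degenerate} if $N=\R[\dl]\otimes P$ for a
finitely generated projective graded submodule $P$, and the map
$B_\lambda:P[\lambda^{\pm1}]\to P^\vee[\lambda^{\pm1}]$ is invertible.
\end{defn}

The last condition does not depend on the choice of $P$. It implies
that the differential operator
\begin{equation}\label{eqn:B}
B_{\dl_z}:P[z]\To P^\vee[z]
\end{equation}
is onto, because $B_\lambda$ divides a power of $\lambda$ and $\dl_z$
is onto. Identify $P^\vee[z]$ with $N^\vee$ by letting $\dl^kq$ pair
with the $k$-th derivative at $z=0$. Then \eqref{eqn:B} sends $pz^n$
to $\eps\circ p_{(n)}$. So every element of $N^\vee$ is a sum of
functionals of this form.

In the next statement, $\gr$ refers to the filtration by powers of
$\V_+$, and $\J(P,\dl)$ is the differential algebra freely generated
by $P$ over $\R$, with prescribed $\dl:\R\to P$ (Appendix
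\ref{app:jets}).

\begin{prop}\label{prop:free}
If $\V$ is non-degenerate, then $\gr\V=S(N)$. If moreover
$\V_{1/2}=0$, then any graded $\R$-linear lift $P\to\V_+$ gives an
isomorphism of differential algebras $\J(P,\dl)\simeq\V$.
\end{prop}
\begin{proof}
The natural map $S(N)\to\gr\V$ is onto. A mode $a_{(n)}$ maps
$\V_+^m$ to $\V_+^{m-1}$, and induces on $\gr\V$ the contraction with
$\eps\circ a_{(n)}\in N^\vee$. Hence the kernel is stable under all
contractions. It meets $\R$ trivially, so it is zero.

If $\V_{1/2}=0$, then $\V_1=P_1$, so $\dl$ maps $\R$ to $P$. The
resulting map $\J(P,\dl)\to\V$ is an isomorphism on $\gr$, and the
filtration is finite in each weight.
\end{proof}

\subsection{Some examples}
\begin{eg}
A finitely generated projective Courant-Dorfman algebra with perfect
form is good, with $\E=\E_0$ and $F=0$. These will correspond to the
algebras generated in weights $0$ and $1$.
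\end{eg}

\begin{eg}\label{eg:triple}
Let $\g$ be a quadratic Lie algebra with a \emph{triple} $(e,x,f)$,
that is, elements satisfying $[x,e]=e$, $[x,f]=-f$, $[e,f]=2x$; they
may all be zero. The grading by $\ad\,x$ and the derivation
$F=-\ad\,f$ make $\g$ good. More generally, one may start with a
Courant algebroid on which $\sltwo$ acts by fibrewise linear
symmetries.
\end{eg}

\section{A preliminary construction: the vacuum algebra}\label{sec:vac}

\subsection{The Courant-Dorfman structure}
Let $\V$ be augmented over $\R$. Make $\V[z]$ into a Poisson vertex
algebra with derivation $D=\dl+\dl_z$, in which $z$ has zero brackets.
Thus, for $\phi,\chi\in\KK[z]$,
$$
\lb{a\phi}{\lambda}{b\chi}=\chi\,\lb{a}{\lambda+\dl_z}{b}_{\to}\phi .
$$
Extend $\eps$ to $\V[z]\to\R[z]$, so that $\eps D=\dl_z\eps$. For
$\xi,\eta\in\V[z]$ put
$$
[\xi,\eta]=\xi_{(0)}\eta,\qquad
s(\xi,\eta)=\sum_{n\geq1}\frac{(-D)^{n-1}}{n!}\,\xi_{(n)}\eta .
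$$
If $H(\lambda)=\lb{\xi}{\lambda}{\eta}$, then $s(\xi,\eta)$ is the
formal difference quotient $(H(0)-H(-D))/D$. It follows from the
axioms that $s$ is symmetric and that
\begin{equation}\label{eqn:s}
[\xi,\eta]+[\eta,\xi]=Ds(\xi,\eta),\qquad
s(\xi,D\eta)=[\xi,\eta],\qquad [D\xi,\eta]=0.
\end{equation}
Moreover, $[\xi,\cdot]$ commutes with $D$ and is a derivation of the
product and of the $\lambda$-bracket, hence also of $s$. Define
$$
\Z=\{\xi\in\V_+[z]\ |\ [\xi,\V_+[z]]\subset\V_+[z]\},\qquad
\I=\V_+^2[z]+D\V_+[z].
$$

\begin{prop}\label{prop:vac}
The quotient $\E(\V)=\Z/\I$ is a Courant-Dorfman algebra over $\R$,
with the induced bracket, the form $\met{\xi}{\eta}=\eps s(\xi,\eta)$,
and the derivation induced by $\dl$. The operator $F=\dl_z$ is an
$\R$-linear skew-symmetric derivation of $\E(\V)$ killing $\dl\R$.
\end{prop}
\begin{proof}
For $\xi,\eta\in\V_+[z]$, the expression
$\eps\lb{\xi}{\lambda}{\eta}$ is $\R$-bilinear and vanishes if either
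argument is in $\V_+^2[z]$. So $\Z$ is an $\R$-module containing $\I$
and $\dl\R$. The identity $rDy=D(ry)-(\dl r)y$ shows that $\I$ is a
submodule. By the Jacobi identity, $\Z$ is closed under the bracket.

Let $\xi\in\Z$. Then $[\xi,\I]\subset\I$, and $\eps s(\xi,\I)=0$ by
the second identity in \eqref{eqn:s}. The first identity then gives
$[\I,\xi]\subset\I$. So the bracket and the form descend to $\Z/\I$.

Let $\xi,\eta\in\Z$. Applying $\eps$ to the first identity in
\eqref{eqn:s} gives $\dl_z\eps s(\xi,\eta)=0$. Hence
$\met{\xi}{\eta}\in\R$, and the identity itself becomes axiom (3).
Next,
$$
\eps[\xi,r]=\eps s(\xi,\dl r)=\met{\xi}{\dl r}\qquad(r\in\R).
$$
With this, applying the derivation $[\xi,\cdot]$ to $r\eta$ gives (1),
and applying it to $s(\eta,\zeta)$ gives (2). Axiom (4) is the Jacobi
identity at $\lambda=\mu=0$. Axioms (5) and (6) follow from
$[Dr,\cdot]=0$.

Finally, $\dl_z$ is a derivation of all the operations on $\V[z]$. It
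preserves $\Z$ and $\I$, and kills $\met{\xi}{\eta}$ and $\dl r$.
\end{proof}

If $\V$ is graded, we give $az^n$ the degree $j=1-\Delta+n$ for
$a\in\V_\Delta$. This is a grading of $\E(\V)$ as in Definition
\ref{def:good}, and $F$ has degree $-1$.

\begin{eg}
For the Virasoro algebra,
$\lb{L}{\lambda}{L}=(\dl+2\lambda)L+c\lambda^3$ with $c\neq0$, the
vacuum algebra is $\sltwo$, spanned by $L$, $Lz$ and $Lz^2$.
\end{eg}

\subsection{The vacuum algebra as a discriminant module}
Suppose now that $\V$ is non-degenerate. Then
$\V_+[z]/\I=N[z]/DN[z]=P[z]$, and $\E(\V)$ is the kernel of
\eqref{eqn:B}. As a graded module with a form and an operator $F$, it
depends only on $(N,B)$.

\begin{prop}\label{prop:linear}
Let $\V$ and $\V'$ be non-degenerate, with $\V_{1/2}=\V'_{1/2}=0$.
\begin{itemize}
\item[(i)] $\E(\V)$ is good, and $\ker F=P$.
\item[(ii)] Every graded $\R$-linear isometry of $\E(\V)$ onto $\E(\V')$
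which commutes with $F$ is induced by a unique graded
$\R[\dl]$-isomorphism $N\to N'$ preserving the two-point functions.
\end{itemize}
\end{prop}
\begin{proof}
Let $\tilde N=N[\dl^{-1}]$, graded by weight, and extend $B_\lambda$
to it with values in $\R[\lambda^{\pm1}]$. Put
$$
(x,y)=-\Res_{\lambda=0}B_\lambda(x,y).
$$
This pairs $\tilde N_w$ with $\tilde N_{-w}$. Up to signs, its matrix
is a diagonal block of $B_1$, which has one block for integral and one
for half-integral weights. So the pairing is perfect. Each $N_w$ is a
direct summand of $\tilde N_w$, and $N\subset N^\perp$. Hence the
induced pairing on $N^\perp/N$ is perfect, and this module is
projective. It is finitely generated, since $N_w=\tilde N_w$ for large
$w$.

There is a canonical isomorphism
$$
\kappa:N[z]/DN[z]\To\tilde N/N,\qquad
y\,z^m/m!\longmapsto(-1)^m\dl^{-m-1}y .
$$
It takes degree $j$ to weight $-j$, and $F$ to $-\dl$. Let $p,q\in P$
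be homogeneous, with $B_\lambda(p,q)=\beta\lambda^k$, and put
$\xi=pz^m/m!$, $\eta=qz^n/n!$. Directly from the definitions,
\begin{align*}
\eps[\xi,\dl^nq]\big|_{z=0}&=\beta\,\delta_{m,n+k}=(\kappa\xi,\dl^nq),\\
\eps s(\xi,\eta)\big|_{z=0}&=(-1)^n\beta\,\delta_{m+n,k-1}=(\kappa\xi,\kappa\eta).
\end{align*}
Thus $\kappa$ identifies $\E=\E(\V)$ isometrically with $N^\perp/N$.

Now $N_w=0$ for $w<1$, so $N^\perp_w=\tilde N_w$ for $w\geq-\hf$.
Since $\dl$ is invertible on $\tilde N$, the map $F$ is onto on $\E_j$
for $j\leq\hf$. Also $B_0=0$ by weight, so the constant polynomials
$P$ lie in $\E$ and form the kernel of $F$. This proves (i).

For the same reason $\tilde N_w=\E_{-w}$ for $w=-\hf,0,\hf$. Therefore
$$
\tilde N=\R[\dl^{\pm1}]\otimes(\E_0\oplus\E_{1/2}),
$$
and $N$ is the kernel of the map $\tilde N_{\geq0}\to\E$ sending
$\dl^ka$ to $(-F)^ka$. The form $B_\lambda$ is determined by its
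values on $\tilde N_0\times\tilde N_0$ and
$\tilde N_{-1/2}\times\tilde N_{1/2}$, where it equals
$-\lambda^{-1}\metr$. Hence an isometry as in (ii) determines an
isomorphism $(N,B)\to(N',B')$, and no other isomorphism can induce it.
The map induced by this isomorphism agrees with the given isometry on
$\E_0$ and $\E_{1/2}$. It therefore agrees with it in all degrees
$\leq\hf$, by applying $F$, and in the remaining degrees by duality.
\end{proof}

\section{Drinfeld-Sokolov reduction}\label{sec:red}

\subsection{The construction}
Let $\E$ be a good Courant-Dorfman algebra. The differential algebra
$\A=\J(\E,\dl)$ is a Poisson vertex algebra with brackets
\begin{equation}\label{eqn:current}
\begin{gathered}
\lb{r}{\lambda}{s}=0,\qquad \lb{a}{\lambda}{r}=-\lb{r}{\lambda}{a}=\rho(a)r,\\
\lb{a}{\lambda}{b}=[a,b]+\lambda\met{a}{b}-\met{Fa}{b}
\end{gathered}
\end{equation}
for $r,s\in\R$ and $a,b\in\E$ (Appendix \ref{app:jets}). It is
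augmented, with $\A_+$ the differential ideal generated by $\E$. If we
give $\E_j$ the weight $1-j$, the bracket has weight $-1$. However,
some generators may have weight $\leq0$, and the reduction removes
them.

Put $P=\ker F$, and choose a graded complement $C$ to $P$. Note that
$\dl\R\subset P$, and that $\E_j\subset C$ for $j>0$. Let $J$ be the
differential ideal generated by $C$, and let
$$
\pi:\A\To\W=\A/J=\J(P,\dl)
$$
be the projection. Then $\W$ is graded with $\W_0=\R$ and
$\W_{1/2}=0$. Consider the normalizer
$$
\K=\{v\in\A\ |\ \lb{v}{\lambda}{J}\subset J[\lambda]\}.
$$
It is a Poisson vertex subalgebra of $\A$, and $\K\cap J$ is a Poisson
vertex ideal of $\K$.

\begin{lem}\label{lem:lift}
$\K+J=\A$.
\end{lem}
\begin{proof}
For $v\in\A$, the formula $t_v(c)=\pi\lb{v}{\lambda}{c}$ defines an
$\R$-linear map $t_v:C\to\W[\lambda]$, and $v\in\K$ if and only if
$t_v=0$. So it suffices to show that every $\R$-linear map
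$C\to\W[\lambda]$ is $t_v$ for some $v\in J$. For $c'\in C_i$,
$u\in\A$ and $v=u\,\dl^kc'$ we have
$$
t_v(c)=\pi\bigl(\lb{c'}{\lambda+\dl}{c}_\to(-\lambda-\dl)^ku\bigr).
$$
By \eqref{eqn:current}, this vanishes if $c$ has degree $>1-i$. For
$c\in C_{1-i}$ it equals $-\met{Fc'}{c}(-\lambda-\dl)^k\pi(u)$. The
elements $(\lambda+\dl)^k\pi(u)$ span $\W[\lambda]$, and $C_i$ is
perfectly paired with $C_{1-i}$ by Lemma \ref{lem:good}. So any given
map can be matched on each graded piece of $C$ in turn, starting from
the top degree.
\end{proof}

Thus $\W=\K/(\K\cap J)$ is a graded Poisson vertex algebra over $\R$.
We denote it by $\W(\E)$ and call it the \emph{Drinfeld-Sokolov
reduction} of $\E$. By construction,
\begin{equation}\label{eqn:dirac}
\lb{\pi v}{\lambda}{\pi w}=\pi\lb{v}{\lambda}{w}\qquad(v\in\K,\ w\in\A).
\end{equation}

In Example \ref{eg:triple}, the fields $a+\met{f}{a}$ satisfy the
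relations of the affine Poisson vertex algebra of $\g$, and we may
take $C=[e,\g]$. Then \eqref{eqn:dirac} is the Dirac bracket on the
slice $f+\ker\ad\,e$. This is the classical $W$-algebra $\W(\g,f)$
\cite{BFORW,DKV}; the level is absorbed into the form.

\subsection{The vacuum algebra of the reduction}
\begin{prop}\label{prop:red}
$\W(\E)$ is non-degenerate, and $\E(\W(\E))\simeq\E$ as good
Courant-Dorfman algebras.
\end{prop}
\begin{proof}
The linearized fields of $\A$ are $\R[\dl]\otimes\E$, with two-point
function $\met{(\lambda-F)a}{b}$. This is invertible over
$\R[\lambda^{\pm1}]$, because $F$ is nilpotent. Its restriction to $C$
is invertible over $\R[\lambda]$, by the triangularity used in Lemma
\ref{lem:lift}. So $\R[\dl]\otimes\E$ is the direct sum of
$\R[\dl]\otimes C$ and its orthogonal complement. The linear part of
any element of $\K\cap\A_+$ lies in that complement. By
\eqref{eqn:dirac}, $\pi$ maps the complement isometrically onto the
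linearized fields $\R[\dl]\otimes P$ of $\W$. Hence $\W$ is
non-degenerate.

Apply Proposition \ref{prop:vac} to the augmented algebra $\A$. We
find that $\E(\A)$ consists of the solutions of $\dl_z\xi=F\xi$ in
$\E[z]$, that is, of the polynomials $\xi_a=\exp(zF)a$ with $a\in\E$.
Since $F$ is a skew-symmetric derivation, \eqref{eqn:current} gives
$$
[\xi_a,\xi_b]=\xi_{[a,b]},\qquad s(\xi_a,\xi_b)=\met{a}{b},\qquad
\dl_z\xi_a=\xi_{Fa},\qquad\xi_{\dl r}=\dl r .
$$
So $\E(\A)\simeq\E$, and the gradings match.

We claim that every class in $\E(\A)$ has a representative in $\K[z]$.
Given $\xi\in\Z(\A)$, use Lemma \ref{lem:lift} to choose
$\zeta\in J[z]$ with $\xi-\zeta\in\K[z]$. Modulo $\I(\A)$, the element
$\zeta$ is congruent to some $\chi\in C[z]$. For $c\in C$, both
$[\xi,c]$ and $[\xi-\zeta,c]$ lie in $\A_+[z]$. Hence
$$
\met{(\dl_z-F)\chi}{c}=\eps[\zeta,c]=0 .
$$
By Lemma \ref{lem:good}, the leading coefficient of $\chi$ must
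vanish. So $\chi=0$ and $\zeta\in\I(\A)$, which proves the claim.

By the claim and \eqref{eqn:dirac}, $\pi$ induces a map
$\E(\A)\to\E(\W)$ preserving all the structure. It is injective,
because it preserves a perfect form. To see that it is onto, lift an
element of $\Z(\W)$ to $\K[z]$. Since $\A_+=\pi^{-1}(\W_+)$, formula
\eqref{eqn:dirac} shows that the lift belongs to $\Z(\A)$.
\end{proof}

\section{The classification}\label{sec:main}

\subsection{The complex of the two-point function}\label{subsec:koszul}
Let $\V$ be non-degenerate. On $\gr\V=S(N)$, let $\{\ \}^0$ be the
$\R$-bilinear $\lambda$-bracket which equals $B_\lambda$ on $N$. Put
$M=\R[\dl]\otimes P^\vee$, with $P_\Delta^\vee$ in weight $1-\Delta$.
We regard elements of $M$ as differential operators $P[z]\to\R[z]$
with constant coefficients; evaluation at $z=0$ identifies $M$ with
the dual of $P[z]$.

Let $d:N\to M$ be the $\R[\dl]$-linear map with
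$(dy)(\xi)=\eps[\xi,y]$. It preserves weights, and it is the transpose
of \eqref{eqn:B}. So it is a split injection of $\R$-modules with
cokernel $\E^\vee$, where $\E=\E(\V)$. Extend $d$ and $\dl$ to
commuting derivations of
$$
\Omega=\bigoplus_{m,k}\Omega^{m,k},\qquad\Omega^{m,k}=S^mN\otimes\Lambda^kM,
$$
with $dM=0$. Then $d$ has bidegree $(-1,1)$, and $(\Omega,d)$ is a
Koszul complex. Its cohomology is therefore
\begin{equation}\label{eqn:koszul}
H(\Omega,d)=\Lambda\E^\vee,\quad\text{concentrated in $m=0$}.
\end{equation}
The class of an element of $\Lambda M$ is obtained by restricting its
arguments to $\E\subset P[z]$. The operator $\dl$ is injective on
$\Omega^{m,k}$ for $(m,k)\neq(0,0)$, since it acts on polynomials in
$m+k$ variables as multiplication by their sum.

Put $C^{m,k}=\Omega^{m,k}/\dl\Omega^{m,k}$. Write $\lambda_i$ for the
action of $\dl$ on the $i$-th factor $M$, and use the relation
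$\dl=0$ to eliminate $\lambda_k$. This identifies $C^{m,1}$ with
$\Hom_\R(P,S^mN)$. It identifies $C^{m,2}$ with the $\R$-bilinear maps
$\psi_\lambda:P\otimes P\to S^mN[\lambda]$ such that
$\psi_\lambda(b,a)=-\psi_{-\lambda-\dl}(a,b)$. In these terms $d$ is
the usual differential of Lie conformal cohomology \cite{BKV}:
\begin{align*}
(dX)_\lambda(a,b)&=\lb{Xa}{\lambda}{b}^0+\lb{a}{\lambda}{Xb}^0,\\
(d\psi)_{\lambda,\mu}(a,b,c)&=\lb{a}{\lambda}{\psi_\mu(b,c)}^0
-\lb{b}{\mu}{\psi_\lambda(a,c)}^0-\lb{\psi_\lambda(a,b)}{\lambda+\mu}{c}^0 .
\end{align*}
Weight-preserving maps $X$, and brackets $\psi$ of weight $-1$, are
the cochains of weight $1$.

A cochain $\psi\in C^{1,2}$ can be evaluated on $\xi,\eta\in P[z]$.
The result is an element $\psi(\xi,\eta)$ of $N[z]/DN[z]=P[z]$.

\begin{lem}\label{lem:koszul}
\begin{itemize}
\item[(i)] For $m\geq2$, every cocycle in $C^{m,k}$ is a coboundary.
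\item[(ii)] A cocycle $\psi\in C^{1,2}$ is a coboundary if
$\psi(\xi,\eta)=0$ for all $\xi,\eta\in\E$.
\end{itemize}
\end{lem}
\begin{proof}
Let $m\geq1$, and represent a cocycle by $\phi\in\Omega^{m,k}$. Then
$d\phi=\dl\gamma$ for some $\gamma\in\Omega^{m-1,k+1}$, and
$d\gamma=0$ because $\dl$ is injective. If $\gamma=d\beta$, then
$\phi-\dl\beta$ is closed, hence exact by \eqref{eqn:koszul}, and we
are done. For $m\geq2$ the element $\gamma$ is exact by
\eqref{eqn:koszul}. This proves (i).

For (ii), integrate by parts to choose the representative $\phi$ in
$P\otimes\Lambda^2M$. The hypothesis says that
$\phi(\xi,\eta)\in P[z]$ is zero for $\xi,\eta\in\E$. Fix such $\xi$
and $\eta$, and let $\zeta\in P[z]$ be arbitrary. Of the three terms
of $(d\phi)(\xi,\eta,\zeta)$, two vanish because $dN$ kills $\xi$ and
$\eta$. The third vanishes because $\phi(\xi,\eta)=0$. Thus
$$
\dl_z\bigl(\gamma(\xi,\eta,\zeta)\bigr)=0\qquad\text{for all }\zeta\in P[z].
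$$
Now $\gamma(\xi,\eta,\cdot)$ is a differential operator with
polynomial coefficients. Composing with $\dl_z$ does not change its
leading coefficient, so it must be zero. In particular $\gamma$
vanishes on $\E^{\otimes3}$, and it is exact by \eqref{eqn:koszul}.
\end{proof}

\subsection{The main theorem}
\begin{thm}\label{thm:main}
The functor $\V\mapsto\E(\V)$ is an equivalence from the groupoid of
non-degenerate graded Poisson vertex algebras over $\R$ with
$\V_{1/2}=0$ to the groupoid of good Courant-Dorfman algebras over
$\R$. In particular, every such $\V$ is isomorphic to the
Drinfeld-Sokolov reduction $\W(\E(\V))$, and $\W(\E)$ is independent
of the choice of $C$ up to a canonical isomorphism.
\end{thm}
\begin{proof}
The functor is well defined by Propositions \ref{prop:vac} and
\ref{prop:linear}, and essentially surjective by Proposition
\ref{prop:red}. It remains to show that every isomorphism
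$\E(\V)\to\E(\V')$ is induced by a unique isomorphism $\V\to\V'$.

\emph{Identifying the differential algebras.} Proposition
\ref{prop:linear} gives an isomorphism $(N,B)\to(N',B')$. For
$r\in\R$, the element $\dl r$ of $\E_0=\tilde N_0$ is $\dl^{-1}$
applied to $\dl r\in N_1=\V_1$. So this isomorphism respects
$\dl:\R\to\V_1$. By Proposition \ref{prop:free}, it lifts to an
isomorphism of graded differential algebras $\V\to\V'$.

We may therefore assume that we have two brackets $\{\ \}$ and
$\{\ \}'$ on one differential algebra $\V=\J(P,\dl)$, with the same
two-point function, inducing the same Dorfman bracket on $\E$. We look
for an automorphism of $\V$ which is the identity on $N$ and
intertwines them.

\emph{The leading term of the difference.} Let $T_\lambda$ be the
difference of the two brackets. Suppose that
\begin{equation}\label{eqn:order}
T_\lambda(P,P)\subset\V_+^m[\lambda];
\end{equation}
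this holds for $m=1$. Since $\lambda T_\lambda(r,y)=-T_\lambda(\dl r,y)$
and $\dl\R\subset P$, skew-symmetry and the Leibniz rules give
$T_\lambda(\V,\V)\subset\V_+^m[\lambda]$. It follows that the
reduction of $T|_{P\times P}$ modulo $\V_+^{m+1}$ is $\R$-bilinear.
It is thus a cochain $\psi\in C^{m,2}$ of weight $1$.

For $a,b,c\in P$ we have
\begin{align*}
\lb{a}{\lambda}{\lb{b}{\mu}{c}}-\lb{a}{\lambda}{\lb{b}{\mu}{c}'}'
&=\lb{a}{\lambda}{T_\mu(b,c)}+T_\lambda(a,\lb{b}{\mu}{c}')\\
&\equiv\lb{a}{\lambda}{\psi_\mu(b,c)}^0\pmod{\V_+^m},
\end{align*}
and similarly for the other two terms of the Jacobi identity.
Subtracting the two Jacobi identities therefore gives $d\psi=0$. If
$m=1$ and $\xi,\eta\in\E$, then $\psi(\xi,\eta)$ is the difference of
the two Dorfman brackets of $\xi$ and $\eta$, which is zero. So in all
cases Lemma \ref{lem:koszul} gives $\psi=dX$, for a weight-preserving
map $X:P\to S^{m+1}N$.

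\emph{Removing it.} Lift $X$ to a graded $\R$-linear map
$\tilde X:P\to\V_+^{m+1}$. It vanishes on $P_1$, because $\V_+^2$
lies in weights $\geq2$. Hence $p\mapsto p+\tilde Xp$ extends to an
automorphism $\Psi$ of the differential algebra $\J(P,\dl)$, congruent
to the identity modulo $\V_+^{m+1}$. For $a,b\in P$,
$$
\Psi^{-1}\lb{\Psi a}{\lambda}{\Psi b}'\equiv
\lb{a}{\lambda}{b}'+(dX)_\lambda(a,b)\equiv\lb{a}{\lambda}{b}\pmod{\V_+^{m+1}},
$$
since the term quadratic in $\tilde X$ lies in $\V_+^{2m}[\lambda]$.
After transporting $\{\ \}'$ by $\Psi$, condition \eqref{eqn:order}
thus holds with $m+1$ in place of $m$. The weights of $P$ are bounded,
while $\V_+^m$ lies in weights $\geq m$. So after finitely many steps
$T=0$. Each $\Psi$ is the identity on $N$, hence on $\E$, and this
proves existence.

\emph{Uniqueness.} Let $\Psi$ be an automorphism of the Poisson vertex
algebra $\V$ inducing the identity on $\E$. By Proposition
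\ref{prop:linear}, it induces the identity on $N$. Suppose that
$(\Psi-1)P\subset\V_+^m$ with $m\geq2$, and let $X\in C^{m,1}$ be the
leading term of $\Psi-1$. Reducing the identity
$\Psi\lb{a}{\lambda}{b}=\lb{\Psi a}{\lambda}{\Psi b}$ modulo $\V_+^m$
gives $dX=0$. By Lemma \ref{lem:koszul}, $X=dh$ with $h\in C^{m+1,0}$
of weight $1$. But $S^{m+1}N$ has no elements of weight $1$, so $X=0$.
By induction on $m$, we get $\Psi=1$.
\end{proof}

\section{Some applications}\label{sec:appl}
In this section $\R=\KK$, and $\V$ is graded with $\V_0=\KK$ and
finitely generated as a differential algebra. In particular, each
$\V_\Delta$ is finite-dimensional. We do not assume that $\V$ is
freely generated.

\subsection{Simplicity and non-degeneracy}
\begin{prop}\label{prop:simple}
$\V$ is simple if and only if it is non-degenerate. In that case it is
freely generated.
\end{prop}
\begin{proof}
Let $\V$ be non-degenerate, and let $v\neq0$ lie in an ideal. Let
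$v_\Delta$ be its component of top weight. By the proof of Proposition
\ref{prop:free}, some product $u$ of homogeneous modes has
$\eps(uv_\Delta)\neq0$. Then $u$ lowers weights by $\Delta$, so $uv$
is a non-zero constant. Thus $\V$ is simple.

Conversely, let $\V$ be simple. The modes span a graded Lie algebra
$\lie$ of derivations of $\V$. Let $\lie_0$ be the subalgebra of those
$\ell$ with $\eps\circ\ell=0$, and let $N^0\subset N$ be the radical
of $B$. The map $\ell\mapsto\eps\circ\ell$ identifies $\lie/\lie_0$
with $(N/N^0)^\vee$. Consider
$$
\mathfrak{m}=\{v\in\V\ |\ \eps(uv)=0\text{ for all }u\in U(\lie)\}.
$$
This is an ideal of the commutative algebra $\V$, stable under the
modes. It is also stable under $\dl$, because $\eps\dl=0$ and
$[\dl,a_{(n)}]=-na_{(n-1)}$. It does not contain $1$, so it is zero.
Hence $\V$ embeds into the graded dual of $U(\lie)/\lie_0U(\lie)$. By
the Poincar\'e-Birkhoff-Witt theorem,
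$$
\dim\V_\Delta\leq\dim S(N/N^0)_\Delta\qquad\text{for all }\Delta .
$$
On the other hand, let $N^1$ be a graded complement to $N^0$. The
contraction argument of Proposition \ref{prop:free} shows that
$S(N^1)\to\gr\V$ is injective. By the inequality it is bijective, so
$N^0=0$.

Torsion elements of the $\KK[\dl]$-module $N$ lie in $N^0$. So $N$ is
free, of finite rank. The determinant of $B_\lambda$ is non-zero and
homogeneous, hence a monomial in $\lambda$. Thus $\V$ is
non-degenerate, and it is freely generated because $\gr\V=S(N)$.
\end{proof}

Together with Theorem \ref{thm:main}, this classifies the simple $\V$
with $\V_{1/2}=0$: they correspond to quadratic Lie algebras with a
good grading and derivation.

\subsection{Algebras of CFT type}
We say that $\V$ is \emph{of CFT type} if there is an $L\in\V_2$ such
that $L_{(0)}=\dl$, $L_{(1)}$ is the weight operator, and
$L_{(2)}\V_1=0$. Skew-symmetry then forces
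$\lb{L}{\lambda}{L}=(\dl+2\lambda)L+c\lambda^3$ for some $c\in\KK$.
This class includes all algebras generated by a Virasoro field and
finitely many primary fields of positive integral or half-integral
weight.

For a symplectic vector space $U$, the algebra $\mathcal{S}(U)$ of
\emph{symplectic bosons} is freely generated by $U$ in weight $\hf$,
with bracket given by the symplectic form. It is of CFT type, with a
Virasoro field $L_U$ quadratic in the generators.

\begin{thm}\label{thm:cft}
Every simple Poisson vertex algebra $\V$ of CFT type is isomorphic to
$\W(\g,f)\otimes\mathcal{S}(U)$, where $\g$ is a quadratic Lie algebra
with a triple $(e,x,f)$ and $U$ is a symplectic vector space. These
data are determined by $\V$ up to isomorphism. Conversely, every such
product is simple and of CFT type.
\end{thm}
\begin{proof}
Put $U=\V_{1/2}$. For $a\in U$, the Jacobi identity gives
$$
[L_{(2)},a_{(n)}]=-(n+1)a_{(n+1)} .
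$$
Also $\eps\circ L_{(2)}=0$. So if $a_{(0)}U=0$, then
$\eps\circ a_{(n)}=0$ for all $n$, and $a=0$ by Proposition
\ref{prop:simple}. Thus $a_{(0)}b$ is a symplectic form on $U$, and
$U$ generates a copy of $\mathcal{S}(U)$.

The modes of $U$ are commuting, locally nilpotent derivations of $\V$,
which restrict to the partial derivatives on $\mathcal{S}(U)$. Hence
$\V=\V'\otimes\mathcal{S}(U)$, where $\V'$ is their common kernel. The
factor $\V'$ is simple and finitely generated, has $\V'_{1/2}=0$, and
is of CFT type with Virasoro field $L-L_U$. So we may assume that
$U=0$.

By Proposition \ref{prop:simple} and Theorem \ref{thm:main},
$\V\simeq\W(\g)$ for the quadratic Lie algebra $\g=\E(\V)$. The
operators $L_{(0)}$, $L_{(1)}$ and $L_{(2)}$ preserve $\V_+$, so $L$,
$Lz$ and $Lz^2$ lie in $\Z$. For $0\leq m,n\leq2$ we find
$$
[Lz^m,Lz^n]\equiv(m-n)Lz^{m+n-1}\pmod{\I}.
$$
So the classes $f=L$, $x=-Lz$ and $e=-Lz^2$ form a triple. For
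$a\in\V_\Delta$, again modulo $\I$,
\begin{align*}
[f,az^n]&=(\dl a)z^n\equiv-F(az^n),\\
[x,az^n]&=-(\dl a)z^{n+1}-\Delta az^n\equiv(1-\Delta+n)az^n .
\end{align*}
Thus $\g$ is as in Example \ref{eg:triple}, and $\V\simeq\W(\g,f)$.

For uniqueness, $\V$ determines $U$ and $\V'$. By Proposition
\ref{prop:red} it then determines $\g$, its form, $\ad\,x$ and
$\ad\,f$, and hence also $\ad\,e$. Two homomorphisms $\sltwo\to\g$
with the same adjoint action coincide, since $\sltwo$ is perfect.

Conversely, the products in question are non-degenerate by Proposition
\ref{prop:red}, hence simple. For dual bases $a_i,a^i$ of $\g$, put
$$
L=\hf\sum_ia_ia^i+f+\dl x-\hf\dl^2e\in\A .
$$
For $b\in\g_j$, formula \eqref{eqn:current} gives
$$
\lb{L}{\lambda}{b}=\dl b+(1-j)\lambda b-\hf\lambda^2[e,b]-\hf\lambda^3\met{e}{b}.
$$
With $C=[e,\g]$, this shows that $L\in\K$, and that $\pi(L)$ makes
$\W(\g,f)$ an algebra of CFT type.
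\end{proof}

Non-reductive Lie algebras cannot be left out of the statement. For
instance, $\g=\sltwo\ltimes\sltwo^\vee$ gives a simple algebra with
two generators of weight $2$. The following condition excludes them.

\begin{cor}\label{cor:simple}
Let $\KK$ be algebraically closed. Let $\V$ be simple and of CFT type,
with $\V_{1/2}=\V_1=0$ and $\V_2=\KK L\neq0$. Then
$\V\simeq\W(\g,f)$, where $\g$ is a simple Lie algebra and $f$ is a
distinguished nilpotent element.

In particular, suppose that a simple algebra of CFT type is freely
generated by $L$ and one field of weight $\Delta>2$. Then $\Delta$ is
$3$, $4$ or $6$, and the algebra is the principal classical
$W$-algebra of type $A_2$, $B_2$ or $G_2$ respectively.
\end{cor}
\begin{proof}
Generators of weight $\Delta$ correspond to irreducible
$\sltwo$-summands of $\g$ of dimension $2\Delta-1$. So $\g$ has no
trivial summand, and the span $\mathfrak{s}$ of the triple is its only
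three-dimensional one.

Let $\mathfrak{a}$ be a non-zero ideal. There are $u\in\mathfrak{a}$,
$y\in\mathfrak{s}$ and $v\in\g$ with
$0\neq\met{[y,u]}{v}=\met{y}{[u,v]}$. So $\mathfrak{a}$ is not
orthogonal to $\mathfrak{s}$. Non-isomorphic irreducible summands are
orthogonal, so $\mathfrak{a}\supset\mathfrak{s}$, and then
$\mathfrak{a}\supset[\mathfrak{s},\g]=\g$. Thus $\g$ is simple. The
centralizer of $\mathfrak{s}$ is zero, so $f$ is distinguished.

If there are two generators, the centralizer of $f$ has dimension $2$.
So $\g$ has rank $2$ and $f$ is principal. The weights of the
generators are then the exponents of $\g$ increased by $1$.
\end{proof}

\subsection{Variational Poisson cohomology}
The standard complex \cite{Roy} of a quadratic Lie algebra $\g$ is the
Chevalley-Eilenberg complex $\Lambda\g^\vee$. We show that it computes
the variational Poisson cohomology $H_{\mathrm{var}}(\V)$ of \cite{DK},
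graded so that $H^0_{\mathrm{var}}$ consists of the Casimir
functionals.

\begin{prop}\label{prop:coh}
For $\V=\W(\g,f)$ and all $k\geq0$,
$$
H^k_{\mathrm{var}}(\V)\simeq H^k(\g)\oplus H^{k+1}(\g).
$$
\end{prop}
\begin{proof}
The basic complex of $\V$ is $\Omega(\V)=\V\otimes\Lambda M$. It
consists of the Lie conformal cochains \cite{BKV} which are
derivations in each argument, and $H_{\mathrm{var}}(\V)$ is the
cohomology of $\Omega(\V)/\dl\Omega(\V)$.

Evaluate a cochain on elements of $\Z$, apply $\eps$, and put $z=0$.
The result vanishes if an argument is in $\I$, so we get a map
$\Omega(\V)\to\Lambda\g^\vee$. The differential of a cochain consists
of terms in which an argument acts on the value, and terms in which
two arguments are bracketed. The former are killed by $\eps$, and the
latter give the Chevalley-Eilenberg differential. So this is a chain
map. It takes $\dl$ to the action of $F$ on cochains.

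Filter both complexes by the polynomial degree plus the cochain
degree. The filtration is finite in each weight, and the associated
graded map is the quasi-isomorphism \eqref{eqn:koszul}. Hence
$H(\Omega(\V))=H(\g)$. The operator $\dl$ acts on it by zero, because
$F$ is inner. The result now follows from the long exact sequence of
$$
0\To\Omega(\V)/\KK\stackrel{\dl}{\To}\Omega(\V)\To\Omega(\V)/\dl\Omega(\V)\To0 .
$$
\end{proof}

\section{Concluding remarks and open ends}\label{sec:concl}

\subsection{Quantization}
For simple $\g$, the algebra $\W(\g,f)$ is the classical limit of the
quantum reduction of \cite{KRW}. So every algebra satisfying the
hypotheses of Corollary \ref{cor:simple} is the classical limit of a
family of vertex algebras. For the deformation theory of such
quantizations in general, see \cite{BN}. Over a ring $\R$, Theorem
\ref{thm:main} suggests that the obstruction to quantizing $\V$ should
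be a characteristic class of $\E(\V)$, as it is for generators of
weights $0$ and $1$ in \cite{Bres}. We have not proved this.

\subsection{Degenerate algebras}
The vacuum algebra of Proposition \ref{prop:vac} is defined for every
augmented $\V$, but in general it is neither finitely generated nor
non-degenerate. In the setting of Section \ref{sec:appl}, the quotient
by the ideal $\mathfrak{m}$ from the proof of Proposition
\ref{prop:simple} is simple. So every algebra of CFT type maps onto
one of the algebras of Theorem \ref{thm:cft}. It would be interesting
to describe the possible kernels. They can be large: classical
orbifolds and cosets are often not even finitely generated
\cite{dBFH}.

\subsection{Infinitely many generators}
The inductive argument in Theorem \ref{thm:main} converges weight by
weight. One may therefore hope for a similar classification of
algebras of $W_\infty$ type, in terms of infinite-dimensional
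quadratic Lie algebras.

\appendix
\section{Jet algebras and current algebras}\label{app:jets}

Let $Q$ be a finitely generated projective $\R$-module with a
derivation $\dl:\R\to Q$. We denote by $\J(Q,\dl)$ the universal
commutative differential $\KK$-algebra equipped with an algebra map
from $\R$ and an $\R$-linear map from $Q$, whose derivation restricts
to the given one on $\R$. If $Q$ is free with basis $q_i$, it is the
polynomial algebra $\R[\dl^kq_i]$. The construction commutes with
localization in $\R$. So in general $\J(Q,\dl)$ is augmented by the
differential ideal generated by $Q$, and
$$
\gr\J(Q,\dl)=S(\R[\dl]\otimes Q).
$$

We now check that \eqref{eqn:current} defines a Poisson vertex algebra
structure on $\J(\E,\dl)$. For $F=0$ this is the construction of
\cite{Bres,EZ}. Put $\omega(a,b)=\met{Fa}{b}$. This form is
$\R$-bilinear and skew-symmetric, and it vanishes on $\dl\R$.

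Extend \eqref{eqn:current} by sesquilinearity and the Leibniz rules.
Axiom (1) of a Courant-Dorfman algebra says that the bracket respects
the module structure of $\E$. Axioms (5) and (6), together with (3),
say that it respects the identification of $\dl r\in\E$ with the
derivative of $r$. Skew-symmetry is axiom (3).

It suffices to check the Jacobi identity on generators. It is trivial
if two of the arguments are in $\R$. If exactly one is, it says that
$\rho$ preserves brackets, which follows from (2), (3) and (5). For
$a,b,c\in\E$, the coefficient of $\mu$ vanishes by (2), the
coefficient of $\lambda$ by (2) and (3), and the $\E$-valued term by
(4). The remaining term is, up to sign,
\begin{multline*}
\rho(a)\omega(b,c)-\rho(b)\omega(a,c)+\rho(c)\omega(a,b)\\
-\omega([a,b],c)-\omega(b,[a,c])+\omega(a,[b,c]).
\end{multline*}
By (2) and (3), this equals $\met{[Fa,b]+[a,Fb]-F[a,b]}{c}$, which is
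zero. In the language of \cite{Roy}, $\omega$ is a $2$-cocycle in the
standard complex, and \eqref{eqn:current} comes from the corresponding
central extension of $\E$.

\end{document}
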